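\documentclass[11pt,draftcls]{IEEEtran}
\usepackage{amsmath,amssymb}
\usepackage{cite}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\qi}{\mathsf{i}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\onecolumn

\begin{document}
\title{On the Capacity of the Compound Dirty-Paper Channel\\[-2mm] with an Unknown Interference Gain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the Gaussian channel $Y=X+\theta S+Z$ when the transmitter knows the interference $S$ non-causally, while the gain $\theta$ is fixed for the whole transmission and is only known to lie in an interval. The capacity is determined to within an absolute constant, for all powers and all intervals. When the interference is as strong as the signal, the capacity is $\log\log \mathrm{SNR}+O(1)$. Thus an arbitrarily short interval of uncertainty removes all the degrees of freedom of dirty-paper coding, yet the capacity is unbounded. The direct part shapes the interference into a Besicovitch set. The converse rests on a Kakeya-type entropy inequality whose constant does not depend on the dimension, proved with the quaternionic Monge--Amp\`ere operator. As an application, the degrees of freedom of the two-antenna broadcast channel are shown to collapse under static channel uncertainty.
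\end{abstract}

\section{Introduction}
Costa \cite{costa}, building on the work of Gel'fand and Pinsker \cite{GP}, showed that additive Gaussian interference known to the transmitter causes no loss of capacity. His scheme needs the exact gain with which the interference reaches the receiver. In cognitive radio and in multi-antenna broadcasting this gain is only estimated. The natural model is then a compound channel, in which one code must work for every gain in a set $\Theta$.

Compound channels with states were introduced by Mitran, Devroye and Tarokh \cite{MDT}, and Gaussian versions were studied in \cite{KELW,GS,KS}. Piantanida and Shamai \cite{PS} derived lower and upper bounds for the compound Gaussian Dirty-Paper (GDP) channel. Rini and Shamai found its capacity within a constant for two gains and for sets of widely separated gains \cite{RS1,RS2}. The case of an interval, which describes an estimation error, has remained open. Let the interference power equal the input power $P$. Then the lower bound of \cite{PS} for an interval stays bounded as $P\to\infty$, while the upper bound is $\frac14\log P+O(1)$.

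The same question arises for the multi-antenna broadcast channel (BC), where a collapse of the degrees of freedom was conjectured in \cite{LSW} for fading and in \cite{WSK} for compound uncertainty. The collapse fails for generic finite sets of gains \cite{GJW,MA}. Davoodi and Jafar \cite{DJ} proved it when the joint density of the gains in $n$ channel uses is at most $f_{\max}^n$. That hypothesis requires fresh uncertainty in every channel use, and it excludes a gain that stays constant.

In this paper we determine the capacity of the compound GDP channel within an absolute constant, for every interval $\Theta$. The problem is geometric. For a fixed message, the points $\mb{x}(\mb{s})+\theta\mb{s}$, $\theta\in\Theta$, form a segment in $\R^n$ with direction $\mb{s}$. A decoding region must therefore contain, up to noise, segments in most directions, and bounding its volume is a Kakeya problem. The Kakeya conjecture was proved in $\R^3$ by Wang and Zahl \cite{WZ}, and a proof in $\R^4$ is given in \cite{OAI}. Kulkarni \cite{Kul} reports a recent manuscript on local smoothing that implies it in every dimension. We have not seen that manuscript, we use none of these results, and we claim no priority in fixed dimension. A coding converse needs more than the conjecture asserts, because $n\to\infty$ at a fixed resolution and all constants must be at most exponential in $n$. The sum-difference inequalities of Katz and Tao \cite{KT,Tao} have this uniformity, but they lose a fixed fraction of the entropy.

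Our converse follows the plan of Dvir's polynomial method \cite{Dvir}, with a potential in place of the polynomial. The choice of the Newtonian kernel $1/|x|$ was suggested by Arsovski's proof of the $p$-adic Kakeya conjecture \cite{Ars}. We work with Alesker's quaternionic Monge--Amp\`ere operator \cite{Ale} and with arguments of Bedford and Taylor \cite{BT}. The direct part uses the digit construction of Besicovitch sets found in \cite{Saw,Kei}. Section \ref{sec-results} states the results, Sections \ref{sec-ineq} and \ref{sec-cap} prove them, and Section \ref{sec-bc} treats the BC.

\section{Problem Statement and Main Results}\label{sec-results}

Logarithms are to base $2$. We write $[M]=\{0,\dots,M-1\}$ and take integer parts coordinatewise. The letter $c$ denotes a positive absolute constant, whose value may change at each occurrence. In particular, $c$ never depends on the dimension $n$.

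\subsection{Definitions and Problem Statement}
The compound GDP channel is
\begin{equation}
\mb{Y}_\theta=\mb{X}+\theta\,\mb{S}+\mb{Z},\qquad \theta\in\Theta=[\theta_{\min},\theta_{\max}]. \label{eq-channel}
\end{equation}
Here $\mb{S}$ and $\mb{Z}$ are independent white Gaussian sequences of length $n$, with powers $Q>0$ and $N>0$.

\begin{definition}[Code and capacity]
A code of rate $R$ has a uniform message $m\in\{1,\dots,\lceil 2^{nR}\rceil\}$ independent of $(\mb{S},\mb{Z})$, an encoder $\mb{X}=\mb{X}(m,\mb{S})$ with $\mathbb{E}\|\mb{X}\|^2\le nP$, and a decoder that observes $\mb{Y}_\theta$. Neither mapping depends on $\theta$. The capacity $C_\Theta$ is the supremum of the rates for which the average error probability can be made to vanish as $n\to\infty$, uniformly in $\theta\in\Theta$.
\end{definition}

\subsection{Capacity to Within a Constant}
Let $\Delta=\theta_{\max}-\theta_{\min}$, and let $\theta_0$ be the point of $\Theta$ nearest to zero. Define the \emph{residual interference power}
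$$
Q_\Theta=\Delta^2\min\Big\{Q,\ \frac{P+N}{\theta_0^2}\Big\},
$$
where the minimum is $Q$ if $\theta_0=0$.

\begin{theorem}[Capacity]\label{theo-cap}
For all $P,Q,N>0$ and every interval $\Theta=[\theta_{\min},\theta_{\max}]$ we have $|C_\Theta-R^\ast|\le c$, where
\begin{equation}
R^\ast=\frac12\log\Big(1+\frac{P}{N+Q_\Theta}\Big)+\log\frac{\log\big(2+Q_\Theta/N\big)}{\log\big(2+Q_\Theta/(P+N)\big)}. \label{eq-main}
\end{equation}
\end{theorem}

The first term treats the residual interference as noise. The second is the gain from nonlinear precoding.

\emph{Asymptotic analysis:} For $\Delta=0$, expression \eqref{eq-main} is Costa's capacity. Now fix $N$ and an interval with $\Delta>0$, put $Q=P^\alpha$ and let $P\to\infty$. For $0<\alpha\le1$,
$$
C_\Theta=\frac{1-\alpha}{2}\log P+\log\log P+O(1).
$$
For $\alpha>1$ the capacity is $\log\log P+O(1)$ if $0\notin\Theta$, and it is bounded if $0\in\Theta$.

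\subsection{An Entropy Inequality in Every Dimension}
The converse rests on the following inequality.

\begin{theorem}[Entropy inequality]\label{theo-ineq}
Let $n\ge1$ and $M\ge2$ be integers. Let $A\in\mathbb{Z}^n$, $B\in[M]^n$ and $W$ be discrete random variables with an arbitrary joint distribution, and put $V_j=\lfloor A+jB/M\rfloor$. Then
\begin{equation}
\frac1M\sum_{j\in[M]}2^{-H(V_j|W)/n}\ \le\ c\,(\log M)\,2^{-H(B|W)/n}. \label{eq-ineq}
\end{equation}
In particular, $\max_j H(V_j|W)\ge H(B|W)-n\log\log M-cn$.
\end{theorem}

\begin{remark}
Suppose a set in $\R^{n+1}$ contains a segment $\{(a(b)+tb,\,t):0\le t\le1\}$ for each $b\in[0,1]^n$. Take $B$ uniform and $A=\lfloor Ma(B/M)\rfloor$. By \eqref{eq-ineq} and Jensen's inequality, the $3/M$-neighborhood of the set in the maximum norm has volume at least $M^{-n-1}\sum_j2^{H(V_j)}\ge(c\log M)^{-n}$. For $n=1$ this is C\'ordoba's bound \cite{Cor}, which is sharp \cite{Kei}. Theorem \ref{theo-ineq} thus contains the Minkowski form of the Kakeya conjecture, uniformly in the dimension.
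\end{remark}

\section{Proof of Theorem \ref{theo-ineq}}\label{sec-ineq}

We let the parameter of each line range over $\R^3$ instead of $\R$. In $\R^3$ the Newtonian capacity of a thin tube equals its length up to a logarithmic factor. We use a notion of mass for potentials on $(\R^3)^n$ that measures $n$-dimensional volume in the same way. A small union of segments then admits a potential of small mass that is very negative on it. Subharmonicity carries this negativity far along each line, to where the lines are disjoint, and there it forces the mass to be large.

\subsection{Potentials and Their Mass}

\emph{Notation}: Let $\HH$ be the quaternions, with units $\qi,\mathsf{j},\mathsf{k}$. Identify $\R^3$ with the imaginary quaternions and put $E=(\R^3)^n\subset\HH^n$. Let $\pi:\HH^n\to E$ delete the real parts. Let $e_1,\dots,e_{3n}$ be the standard real basis of $E$, viewed as column vectors in $\HH^n$. A star denotes the conjugate transpose.

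We use the following linear algebra \cite{Ale}. A quaternionic $n\times n$ matrix $\Gamma=\Gamma^*$ is unitarily diagonalizable, with $n$ real eigenvalues. Their product $\det\Gamma$, the Moore determinant, is a homogeneous polynomial of degree $n$ in the real coordinates of $\Gamma$. By the min-max principle, $0\preceq\Gamma\preceq\Gamma'$ implies $0\le\det\Gamma\le\det\Gamma'$.

For a real function $u$ on $E$, with real Hessian $D^2u$, define the self-adjoint matrix
$$
\mc{H}u=\sum_{k,l=1}^{3n}(\partial_k\partial_lu)\,e_ke_l^*.
$$
For $w\in\HH^n$ we have
\begin{equation}
w^*(\mc{H}u)w=\sum_{k,l}(\partial_k\partial_lu)\,\mathrm{Re}\big(\overline{e_k^*w}\;e_l^*w\big)=\sum_{q\in\{1,\qi,\mathsf{j},\mathsf{k}\}}D^2u\big[\pi(wq),\pi(wq)\big]. \label{eq-form}
\end{equation}
Indeed, $\mathrm{Re}(\bar\alpha\beta)=\sum_q\mathrm{Re}(\alpha q)\mathrm{Re}(\beta q)$, and $\mathrm{Re}(e_k^*wq)$ is the $k$-th coordinate of $\pi(wq)$. The right side of \eqref{eq-form}, evaluated at $x$, is the Laplacian of $q\mapsto u(x+\pi(wq))$ at $q=0$.

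Call a continuous $u$ \emph{plurisubharmonic} (psh) if $q\mapsto u(x+\pi(wq))$ is subharmonic on $\HH=\R^4$ for all $x\in E$ and $w\in\HH^n$. This property is local. It is preserved by translation, by mollification, by convex nondecreasing functions of several psh functions, and by suprema that are continuous. We record three consequences of the definitions.
\begin{itemize}
\item[(P1)] A smooth $u$ is psh if and only if $\mc{H}u\succeq0$. Also $\mathrm{tr}\,\mc{H}u=\mathrm{tr}\,D^2u$, and $D^2u\preceq D^2v$ implies $\mc{H}u\preceq\mc{H}v$.
\item[(P2)] If $u$ is psh and $\beta\in\R^n$, then $s\mapsto u(x+\beta s)$ is subharmonic on $\R^3$.
\item[(P3)] If $u(x)=\sum_ig_i(x_i)$ with $x_i\in\R^3$, then $\mc{H}u$ is diagonal, and its entries are the Laplacians $\nabla^2g_i(x_i)$.
\end{itemize}
Let $\mc{P}$ be the class of psh functions with Lipschitz gradient. Each $u\in\mc{P}$ has a second-order Taylor expansion almost everywhere, with $\mc{H}u\succeq0$. Its \emph{mass} is
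$$
\mc{M}(u)=\int_E\det\mc{H}u\;dx .
$$
The next three lemmas are analogues of standard facts \cite{Ale,BT}. We prove them in the form needed here.

\begin{lemma}\label{lem-null}
If $f$ has compact support and Lipschitz gradient, then $\int_E\det\mc{H}f\,dx=0$.
\end{lemma}

\begin{IEEEproof}
By mollification and bounded convergence we may assume that $f$ is smooth. Let $\mc{D}$ be the symmetric real $n$-linear form with $\mc{D}(\Gamma,\dots,\Gamma)=\det\Gamma$. On the Fourier side, $\mc{H}$ is multiplication by $-\xi\xi^*$, $\xi\in E$. Hence $\int\det\mc{H}f$ is a constant multiple of the integral of
$$
\mc{D}(\xi_1\xi_1^*,\dots,\xi_n\xi_n^*)\,\hat f(\xi_1)\cdots\hat f(\xi_n)
$$
over the subspace $\xi_1+\dots+\xi_n=0$. On this subspace the $n$ vectors are linearly dependent, so some nonzero $w\in\HH^n$ satisfies $\xi_k^*w=0$ for every $k$. Therefore $\det(\sum_kt_k\xi_k\xi_k^*)=0$ for all real $t_1,\dots,t_n$. The coefficient of $t_1\cdots t_n$ in this polynomial is $n!\,\mc{D}(\xi_1\xi_1^*,\dots,\xi_n\xi_n^*)$, so the integrand vanishes.
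\end{IEEEproof}

\begin{lemma}[Comparison]\label{lem-comp}
Let $u,v\in\mc{P}$, and suppose that $\{u<v\}$ is bounded. If $F\subset E$ is compact and $u<v$ on $\partial F$, then $\int_F\det\mc{H}v\,dx\le\mc{M}(u)$.
\end{lemma}

\begin{IEEEproof}
Choose $\epsilon>0$ with $v-u>2\epsilon$ on $\partial F$. Let $\chi$ be smooth and convex, with $\chi(t)=0$ for $t\le0$ and $\chi(t)=t-\epsilon$ for $t\ge2\epsilon$. Put $\tilde v=v-\epsilon$ on $F$ and $\tilde v=u+\chi(v-u)$ off $F$. The two expressions agree near $\partial F$. The second is a convex nondecreasing function of $(u,v)$, and it equals $u$ outside a bounded set. Thus $\tilde v\in\mc{P}$.

Take an open ball $\Omega$ containing $F$ and the support of $\tilde v-u$, and a smooth compactly supported $\zeta$ equal to $1$ on $\Omega$. Apply Lemma \ref{lem-null} to $\zeta\tilde v$ and to $\zeta u$, and subtract. This gives $\int_\Omega\det\mc{H}\tilde v=\int_\Omega\det\mc{H}u$. Both integrands are nonnegative, and $\mc{H}\tilde v=\mc{H}v$ on $F$.
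\end{IEEEproof}

Call a function $\psi$ on $E$ a \emph{barrier} if it is smooth, negative and psh, has bounded first and second derivatives, and tends to zero at infinity.

\begin{lemma}[Envelope]\label{lem-env}
For any barriers $\psi_1,\dots,\psi_r$ there exists $u\in\mc{P}$ with
$$
\sum_k\psi_k\le u\le\min_k\psi_k\qquad\text{and}\qquad\mc{M}(u)\le\sum_k\mc{M}(\psi_k).
$$
\end{lemma}

\begin{IEEEproof}
Put $\psi=\min_k\psi_k$. For some $\Lambda$, the function $\psi$ is $\Lambda$-Lipschitz and satisfies $\psi(x+y)+\psi(x-y)\le2\psi(x)+\Lambda|y|^2$. Call a psh function admissible if it is at most $\psi$, and let $u$ be the supremum of all admissible functions. The sum $\sum_k\psi_k$ is admissible, which gives the two pointwise bounds.

If $v$ is admissible, so is $v(\cdot+y)-\Lambda|y|$. Hence $u$ is Lipschitz, and therefore psh. Next, $\frac12[u(\cdot+y)+u(\cdot-y)-\Lambda|y|^2]$ is admissible, so it is at most $u$. Every mollification of $u$ thus has real Hessian at most $\Lambda\,\mathrm{Id}$, with nonnegative trace by (P1). These Hessians are then uniformly bounded, and $u\in\mc{P}$.

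Let $x_0$ be a point where $u$ has a second-order Taylor polynomial $T$, with $\mc{H}u(x_0)\succeq0$. If $u(x_0)=\psi_k(x_0)$ for some $k$, then $\psi_k-u$ has a minimum at $x_0$. By (P1), $\det\mc{H}u(x_0)\le\det\mc{H}\psi_k(x_0)$.

If instead $u(x_0)<\psi(x_0)$, we claim that $\det\mc{H}u(x_0)=0$. Otherwise $\mc{H}u(x_0)$ is positive definite, and for some $\epsilon>0$ the polynomial
$$
T_\rho(x)=T(x)-2\epsilon|x-x_0|^2+\epsilon\rho^2
$$
is psh. For small $\rho$ we have $T_\rho<\psi$ on the ball $|x-x_0|\le\rho$, and $T_\rho<u$ near its boundary. Replacing $u$ by $\max(u,T_\rho)$ on this ball gives an admissible function that exceeds $u$ at $x_0$, a contradiction.

Hence $\det\mc{H}u\le\sum_k\det\mc{H}\psi_k$ almost everywhere.
\end{IEEEproof}

\subsection{A Barrier for One Cell}
For $\ell\ge2$, let $\mc{T}_\ell\subset\R^3$ be the set of points within distance $1$ of the segment $\{\tau\qi:|\tau|\le\ell\}$. Define
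$$
G_\ell(x)=\frac1{\log\ell}\int_{-\ell}^{\ell}\frac{d\tau}{\sqrt{1+|x-\tau\qi|^2}},\qquad x\in\R^3.
$$
Since $-\nabla^2(1+|x|^2)^{-1/2}=3(1+|x|^2)^{-5/2}$, the function $G_\ell$ is superharmonic. For $x\in\mc{T}_\ell$ there is $\tau_0\in[-\ell,\ell]$ with $|x-\tau\qi|\le1+|\tau-\tau_0|$ for all $\tau$. Direct integration then gives
\begin{equation}
0<G_\ell<c_1\ \text{ on }\R^3,\qquad G_\ell\ge c\ \text{ and }\ -\nabla^2G_\ell\ge\frac{c}{\log\ell}\ \text{ on }\mc{T}_\ell, \label{eq-G}
\end{equation}
where $c_1$ is an absolute constant.

\begin{lemma}\label{lem-cell}
For each $\ell\ge2$ there is a barrier $\psi$ with $\psi\le-c$ on $\mc{T}_\ell^{\,n}$ and
$$
\mc{M}(\psi)\le\Big(\frac{c\,\ell}{n\log\ell}\Big)^n.
$$
\end{lemma}

\begin{IEEEproof}
Put
$$
\psi(x)=-\Big(\frac1n\sum_{i=1}^nG_\ell(x_i)^{-2}\Big)^{-1/2}.
$$
The power mean of exponent $-2$ is concave and increasing. So $\psi$ is a convex nondecreasing function of the psh functions $-G_\ell(x_i)$, and it is psh. For fixed $\ell$, the function $G_\ell^{-2}$ is comparable to $1+|x_i|^2$ and has a bounded Hessian. It follows that $\psi$ is a barrier. By \eqref{eq-G}, $\psi\le-c$ on $\mc{T}_\ell^{\,n}$.

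Let $\gamma=4\ell/\log\ell$. We have $G_\ell(x_i)\le\gamma/|x_i|$ for $|x_i|\ge2\ell$, so $G_\ell(x_i)^{-2}\ge(|x_i|^2-4\ell^2)/\gamma^2$ everywhere. Put $\rho=(1+|x|^2)^{1/2}$ and $\phi=-3\gamma\sqrt n/\rho$ on $E$. Then $\phi<\psi$ for all large $|x|$. From $\sum_ke_ke_k^*=3\,\mathrm{Id}$ we get
$$
\mc{H}\phi=9\gamma\sqrt n\,\rho^{-3}\big(\mathrm{Id}-\rho^{-2}xx^*\big)\succeq0,\qquad\det\mc{H}\phi=(9\gamma\sqrt n)^n\rho^{-3n-2}.
$$
The integral of $\rho^{-3n-2}$ over $\R^{3n}$ equals the volume of the unit ball of $\R^{3n}$, which is at most $(c/n)^{3n/2}$. Thus $\mc{M}(\phi)\le(c\gamma/n)^n$.

Let $F$ be a large closed ball about the origin, and choose $\epsilon>0$ with $\phi<\psi-\epsilon$ on $\partial F$. The set $\{\phi<\psi-\epsilon\}$ is bounded. Lemma \ref{lem-comp} gives $\int_F\det\mc{H}\psi\le\mc{M}(\phi)$, and we let $F$ grow.
\end{IEEEproof}

\subsection{The Inequality for Sets}

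\begin{lemma}\label{lem-sets}
Let $\mc{B}\subseteq[M]^n$ be nonempty, let $a:\mc{B}\to[M]^n$ be arbitrary, and put $\mc{K}_j=\{\lfloor a(b)+jb/M\rfloor:b\in\mc{B}\}$. Then
$$
\frac1M\sum_{j\in[M]}|\mc{K}_j|^{-1/n}\le c\,M^{1/n}(\log M)\,|\mc{B}|^{-1/n}.
$$
\end{lemma}

\begin{IEEEproof}
Write $\lambda_j=|\mc{K}_j|^{-1/n}$ and $\bar\lambda=\frac1M\sum_j\lambda_j$.

\emph{A potential of small mass:} Take $\psi$ from Lemma \ref{lem-cell} with $\ell=3M$. Apply Lemma \ref{lem-env} to the barriers $\lambda_j\psi(x-My\qi)$, for $j\in[M]$ and $y\in\mc{K}_j$. We obtain a negative $u\in\mc{P}$ that tends to zero at infinity. Since $\sum_j|\mc{K}_j|\lambda_j^n=M$, it satisfies
\begin{equation}
\mc{M}(u)\le M\Big(\frac{cM}{n\log M}\Big)^n,\qquad u\le-c\lambda_j\ \text{ on }My\qi+\mc{T}_{3M}^{\,n}\quad(y\in\mc{K}_j). \label{eq-u}
\end{equation}

\emph{Propagation along a line:} Fix $b\in\mc{B}$, a vector $\beta\in b+[0,1]^n$, and $z\in E$ with all $|z_i|\le\frac12$. Define
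$$
x(s)=z+M\big(a(b)\qi+\beta s\big),\qquad f(s)=-u(x(s)),\qquad s\in\R^3.
$$
By (P2), $f$ is positive and superharmonic. Put $\epsilon=1/(2M^2)$, and let $\nu$ be the law of $t\qi+\epsilon\omega$, where $t$ and $\omega$ are independent and uniform on $[0,1]$ and on the unit sphere.

Suppose $j/M\le t<(j+1)/M$, and let $y=\lfloor a(b)+jb/M\rfloor$. Then $a(b)+t\beta-y\in[0,3]^n$. Moreover $|z_i+M\beta_i\epsilon\omega|\le1$, because $\beta_i\le M$. Hence $x(t\qi+\epsilon\omega)\in My\qi+\mc{T}_{3M}^{\,n}$, and \eqref{eq-u} gives
\begin{equation}
\int f\,d\nu\ge c\bar\lambda. \label{eq-fnu}
\end{equation}
By Newton's theorem on the potential of a sphere, for every $s'\in\R^3$,
\begin{equation}
\int\frac{d\nu(s)}{|s-s'|}=\int_0^1\frac{dt}{\max\{|s'-t\qi|,\epsilon\}}\le\frac{c\log M}{1+|s'|}\le\frac{cM\log M}{|2M\qi-s'|}. \label{eq-newton}
\end{equation}
The Riesz decomposition theorem \cite[Ch.~4]{AG} states that a nonnegative superharmonic function on $\R^3$ has the form $f(s)=f_\infty+\int|s-s'|^{-1}d\mu(s')$, with a constant $f_\infty\ge0$ and a positive measure $\mu$. Integrating \eqref{eq-newton} against $\mu$ gives $\int f\,d\nu\le cM(\log M)f(2M\qi)$. Together with \eqref{eq-fnu}, this yields
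\begin{equation}
u\big(x(2M\qi)\big)\le-2\eta,\qquad\text{where }\ \eta=\frac{c\bar\lambda}{M\log M}. \label{eq-far}
\end{equation}

\emph{Counting at a distance:} Let $F$ be the compact set of all points $x(2M\qi)$, as $b$, $\beta$ and $z$ vary. It lies in $\mc{T}_{3M^3}^{\,n}$. For each $b\in\mc{B}$ it contains a product of $n$ cylinders of radius $\frac12$ about the $\qi$-axis, the $i$-th of which lies over the interval $2M^2b_i+(M^2,2M^2)$. These products are disjoint, so $\mathrm{vol}(F)\ge|\mc{B}|\,(cM^2)^n$. Define
$$
v(x)=-\eta-\frac{\eta}{c_1n}\sum_{i=1}^nG_{3M^3}(x_i).
$$
By (P3) and \eqref{eq-G}, $v\in\mc{P}$, $-2\eta<v<-\eta$, and $\det\mc{H}v\ge\big(c\eta/(n\log M)\big)^n$ on $F$. By \eqref{eq-far}, $u<v$ on $F$. The set $\{u<v\}$ is bounded because $u$ tends to zero at infinity. Lemma \ref{lem-comp} and \eqref{eq-u} now give
$$
|\mc{B}|\Big(\frac{cM^2\eta}{n\log M}\Big)^n\le\mc{M}(u)\le M\Big(\frac{cM}{n\log M}\Big)^n.
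$$
Thus $|\mc{B}|^{1/n}M\eta\le cM^{1/n}$. Substituting the value of $\eta$ proves the lemma.
\end{IEEEproof}

\subsection{From Sets to Entropies}
Replace $A$ by $A\bmod M$. The new $V_j$ lies in $[2M]^n$ and is congruent to the old one modulo $M$, so $H(V_j|W)$ grows by at most $n$. This only changes the constant in \eqref{eq-ineq}, and we may assume $A\in[M]^n$.

Fix $\epsilon>0$ and take $k$ independent copies of $(W,A,B)$. By the law of large numbers, for large $k$ there is a value $w^k$ such that, with conditional probability at least $\frac12$,
$$
P(B^k|w^k)\le2^{-k(H(B|W)-\epsilon)}\quad\text{and}\quad P(V_j^k|w^k)\ge2^{-k(H(V_j|W)+\epsilon)}\ \text{ for all }j.
$$
Let $\mc{B}\subseteq[M]^{nk}$ be the set of values of $B^k$ that occur in this event. For $b\in\mc{B}$, let $a(b)$ be a value of $A^k$ that occurs with it in this event. Then
$$
|\mc{B}|\ge\tfrac12\,2^{k(H(B|W)-\epsilon)},\qquad|\mc{K}_j|\le2^{k(H(V_j|W)+\epsilon)}.
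$$
Apply Lemma \ref{lem-sets} in dimension $nk$. Letting $k\to\infty$ removes the factor $M^{1/(nk)}$, and letting $\epsilon\to0$ gives \eqref{eq-ineq}. \hfill$\blacksquare$

\section{Proof of Theorem \ref{theo-cap}}\label{sec-cap}

\emph{Notation}: By scaling we take $N=1$. Put
$$
p=\sqrt{1+P},\qquad\sigma=\min\{\sqrt Q,\ p/|\theta_0|\},\qquad L=\Delta\sigma=\sqrt{Q_\Theta},\qquad J=\operatorname{arsinh}(L/p).
$$
For $x>0$, the quantities $\operatorname{arsinh}x$, $\ln(1+x)$ and $\frac{x}{1+x}\log(2+x^2)$ agree up to absolute constant factors. Hence, up to an absolute additive constant,
\begin{equation}
R^\ast\ \text{ equals }\ \log p\ \text{ if }L<1,\qquad\text{and}\qquad\log\frac{\log(2+L)}{J}\ \text{ if }L\ge1. \label{eq-simple}
\end{equation}

\subsection{Upper Bound on the Capacity}
Revealing $\theta\mb{S}$ to the decoder gives $C_\Theta\le\log p$, which settles the case $L<1$. Assume $L\ge1$ and let $R$ be achievable.

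Write $\mb{S}=\sigma(\mb{D}+\mb{S}')$ with $\mb{D}\in\mathbb{Z}^n$ and $\mb{S}'\in[0,1)^n$. Set $M=\lceil L\rceil+1$ and
\begin{equation}
W=(m,\mb{D}),\qquad A=\lfloor\mb{X}+\theta_{\min}\sigma\mb{S}'\rfloor,\qquad B=\lfloor L\mb{S}'\rfloor,\qquad\vartheta_j=\theta_{\min}+j\Delta/M. \label{eq-AB}
\end{equation}
Let $\mb{Y}_j$ be the output for the gain $\vartheta_j$, $j\in[M]$. Then $\mb{Y}_j-\vartheta_j\sigma\mb{D}=V_j+\mb{E}_j+\mb{Z}$ for some $\mb{E}_j\in[0,3]^n$. So $H(V_j|\mb{Y}_j,W)\le H(\lfloor\mb{E}_j+\mb{Z}\rfloor)\le cn$. Since $h(\mb{Y}_j|V_j,W)\ge h(\mb{Z})\ge0$, we get
\begin{equation}
h(\mb{Y}_j|W)=I(V_j;\mb{Y}_j|W)+h(\mb{Y}_j|V_j,W)\ge H(V_j|W)-cn. \label{eq-hV}
\end{equation}
The message is independent of $\mb{D}$. Fano's inequality and the power constraint therefore give
\begin{equation}
nR-o(n)\le I(m;\mb{Y}_j|\mb{D})=h(\mb{Y}_j|\mb{D})-h(\mb{Y}_j|W)\le n\log(p+|\vartheta_j|\sigma)-H(V_j|W)+cn. \label{eq-fano}
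\end{equation}

Adding an independent uniform variable on $[0,1)$ to each coordinate of $\mb{D}$ shows that $H(\mb{D})\le\frac n2\log\big(2\pi e(\sqrt Q/\sigma+1)^2\big)$. As $\sigma\le\sqrt Q$, this gives $h(\mb{S}'|\mb{D})=h(\mb{S}/\sigma)-H(\mb{D})\ge-n$. Hence
\begin{equation}
H(B|W)=H(B|\mb{D})\ge h(L\mb{S}'|\mb{D})\ge n\log L-n. \label{eq-HB}
\end{equation}
Insert \eqref{eq-fano} and \eqref{eq-HB} in Theorem \ref{theo-ineq}, and use $M\le3L$. We obtain
$$
2^R\sum_{j\in[M]}\frac1{p+|\vartheta_j|\sigma}\le c\log(2+L).
$$
Choose $j_0$ with $|\vartheta_{j_0}-\theta_0|\le\Delta/M$. Since $|\theta_0|\sigma\le p$ and $L\le M$, we have $p+|\vartheta_j|\sigma\le3p+|j-j_0|$. The sum is thus at least
$$
\sum_{i\in[M]}\frac1{3p+i}\ge\ln\Big(1+\frac{L}{3p}\Big)\ge cJ.
$$
By \eqref{eq-simple}, $R\le R^\ast+c$. \hfill$\blacksquare$

\begin{remark}
The argument uses only the $M$ equally spaced gains $\vartheta_j$, and it allows the decoder to know $\theta$. So Theorem \ref{theo-cap} also holds for every subset of the interval that contains these gains, including finite sets as in \cite{PS}.
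\end{remark}

\subsection{Lower Bound on the Capacity}
If $P<1$, then $R^\ast\le c$ by \eqref{eq-simple}, and there is nothing to prove. Assume $P\ge1$. The encoder will expand the interference in binary and cancel each digit with a different guess of the gain.

\begin{lemma}\label{lem-code}
Let $\delta>0$, and let $x_1,x_2,\dots$ be real numbers with $|x_k|\le pe^{k/2}$. Suppose that for every $x\in[-L,L]$ there is an integer $k\ge0$ with
\begin{equation}
2^k+\sum_{i\ge1}2^{-i}|x-x_{k+i}|\le c\,\delta\,(p+|x|). \label{eq-seq}
\end{equation}
Then $C_\Theta\ge\log(1/\delta)-c$.
\end{lemma}

\begin{IEEEproof}
Let $\kappa=1/20$ and $R_0=\log(\sqrt Q/\sigma)+c$, with a large constant $c$.

\emph{Code Generation:} For each message $m$ draw $\mb{g}(m)$ uniformly from $[-\sqrt P/2,\sqrt P/2]^n$. Also draw $\lceil2^{nR_0}\rceil$ white Gaussian sequences $\mb{u}(m,l)$ of power $Q$. All draws are independent.

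\emph{Encoding:} Find $l$ such that $\mb{b}=\mb{S}-\mb{u}(m,l)$ lies in $[-\kappa\sigma,\kappa\sigma]^n$, and send zero if there is none. When $\|\mb{S}\|^2\le2nQ$, each $l$ succeeds with probability at least $(c\sigma/\sqrt Q)^n$. So the search fails with vanishing probability. Write $b_i=\kappa\sigma\sum_{k\ge1}\varepsilon_{ik}2^{-k}$ with signs $\varepsilon_{ik}=\pm1$, and send $\mb{X}=\mb{g}(m)+\mb{a}$, where
$$
a_i=-\theta_0b_i-\kappa\sum_{k\ge1}\varepsilon_{ik}2^{-k}x_k.
$$
Since $|a_i|\le6\kappa p\le\sqrt P/2$, the power constraint holds.

For $\theta\in\Theta$ put $x=(\theta-\theta_0)\sigma$, so that $|x|\le L$ and $|x|\le|\theta|\sigma$. Then
$$
\mb{Y}_\theta-\mb{g}(m)-\theta\mb{u}(m,l)=\mb{a}+\theta\mb{b}+\mb{Z},\qquad a_i+\theta b_i=\kappa\sum_{k\ge1}\varepsilon_{ik}2^{-k}(x-x_k).
$$
Let $k_\theta$ be the index in \eqref{eq-seq}, and let $2^{k_\theta}r_\theta$ be the left side of \eqref{eq-seq}, so that $r_\theta\ge1$. The sum of the first $k_\theta$ terms of the last series lies in a fixed set $\mc{C}_\theta$ of at most $2^{k_\theta}$ points. The rest of the series is at most $r_\theta$ in absolute value.

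\emph{Decoding:} Fix a finite $Q^{-1/2}$-net $\Theta'$ of $\Theta$. The decoder outputs $m$ if it is the only message for which, for some $l$ and some $\theta'\in\Theta'$, the vector $\mb{Y}-\mb{g}(m)-\theta'\mb{u}(m,l)$ is within Euclidean distance $4r_{\theta'}\sqrt n$ of $\mc{C}_{\theta'}^n$.

\emph{Error analysis:} Suppose that encoding succeeds, $\|\mb{S}\|^2\le2nQ$ and $\|\mb{Z}\|^2\le2n$. Each $\theta\in\Theta$ has a neighbor $\theta'\in\Theta'$ with $\|\mb{Y}_\theta-\mb{Y}_{\theta'}\|\le\sqrt{2n}$. So the true message passes the test for every $\theta$. If a false message $m'$ passes for some $\theta$, then
$$
\mathrm{dist}\big(\mb{Y}_{\theta'}-\mb{g}(m')-\theta''\mb{u}(m',l'),\ \mc{C}_{\theta''}^n\big)\le6r_{\theta''}\sqrt n
$$
for some $l'$ and some $\theta',\theta''\in\Theta'$. The vector $\mb{g}(m')+\theta''\mb{u}(m',l')$ is independent of $\mb{Y}_{\theta'}$, and its density is at most $\big(c/(p+|\theta''|\sqrt Q)\big)^n$. A ball of radius $6r\sqrt n$ has volume at most $(cr)^n$. By \eqref{eq-seq}, each such event has probability at most
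$$
\Big(c\,\delta\,\frac{p+|\theta''|\sigma}{p+|\theta''|\sqrt Q}\Big)^n\le\Big(\frac{c\,\delta\,\sigma}{\sqrt Q}\Big)^n.
$$
The last step holds because either $\sigma=\sqrt Q$ or $p=|\theta_0|\sigma\le|\theta''|\sigma$. The union over $m',l',\theta',\theta''$ has vanishing probability if $R<\log(1/\delta)-c$. None of the events we have bounded depends on $\theta$. Hence some sequence of codebooks is reliable for all $\theta\in\Theta$ at once.
\end{IEEEproof}

It remains to choose the sequence. If $L<1$, take all $x_k=0$ and $\delta=1/p$. Then \eqref{eq-seq} holds with $k=0$, and $C_\Theta\ge\log p-c$.

If $L\ge1$, put $K=1+\lfloor\frac12\log\min\{L,p\}\rfloor$ and $\delta=3J/K$. We claim that
\begin{equation}
C_\Theta\ge\log(K/J)-c. \label{eq-KJ}
\end{equation}
This is trivial if $\delta>\frac12$, so assume $\delta\le\frac12$. Let a point move at speed $\delta$ from $0$ to $J$, then to $-J$, and then stop. The trip takes time $K$. Let $\tau_k$ be its position at time $k-1$, and put $x_k=p\sinh\tau_k$. Then $|x_k|\le pe^{k/2}$.

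Every $x\in[-L,L]$ equals $p\sinh\tau$ for some $|\tau|\le J$, and $|\tau-\tau_{k+1}|\le\delta$ for some $0\le k\le K$. For this $k$ we have $|\tau-\tau_{k+i}|\le i\delta$ for all $i\ge1$. Therefore
$$
|x-x_{k+i}|\le i\delta\,e^{i/2}\,p\cosh\tau\le i\,e^{i/2}\,\delta\,(p+|x|).
$$
The series $\sum_ii\,(\sqrt e/2)^i$ converges. Moreover $K2^K\le c\min\{L,p\}\le c\,pJ$, so $2^k\le c\,\delta p$. Thus \eqref{eq-seq} holds, and Lemma \ref{lem-code} gives \eqref{eq-KJ}.

Since also $C_\Theta\ge0$, we get $C_\Theta\ge\log\big((K+J)/J\big)-c$. Finally $K+J\ge c\log(2+L)$, and \eqref{eq-simple} gives $C_\Theta\ge R^\ast-c$. \hfill$\blacksquare$

\section{Application Example: Compound Two-Antenna Broadcast Channel}\label{sec-bc}

A transmitter with two antennas and total power $P$ sends independent messages $m_1$ and $m_2$ to two receivers, which observe
\begin{equation}
\mb{Y}^{(1)}=\mb{X}_1+\mb{Z}_1,\qquad\mb{Y}^{(2)}_\theta=\theta\,\mb{X}_1+\mb{X}_2+\mb{Z}_2,\qquad\theta\in\Theta. \label{eq-bc}
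\end{equation}
The noises are white Gaussian with unit power, and $\theta$ does not vary in time. The sum degrees of freedom are $2$ when $\theta$ is known, and $3/2$ for generic finite sets $\Theta$ of two or more gains \cite{GJW}. For an interval they drop to $1$, although the first channel is known exactly.

\begin{theorem}\label{theo-bc}
For every fixed interval $\Theta$ with $\Delta>0$, the sum capacity of \eqref{eq-bc} is
$$
\tfrac12\log P+\log\log P+O(1)\qquad\text{as }P\to\infty.
$$
\end{theorem}

\begin{IEEEproof}
In this proof constants may depend on $\Theta$. For the direct part, let $\mb{X}_1$ carry $m_1$ at rate $\frac12\log P-c$, with codewords of energy at most $nP/2$. Lemma \ref{lem-code} uses the law of the state only through the bound $\|\mb{S}\|^2\le2nQ$. So it applies with $\mb{S}=\mb{X}_1$, with $Q=P/2$ and with input power $P/2$. By \eqref{eq-main}, it delivers $m_2$ at rate $\log\log P-c$.

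For the converse, use the definitions \eqref{eq-AB} with $\mb{S}=\mb{X}_1$, $\mb{X}=\mb{X}_2$, $m=m_2$, $\sigma=\sqrt P$ and $L=\Delta\sqrt P$. The power constraint gives $H(\mb{D})\le cn$. The pair $(\mb{D},B)$ determines each coordinate of $\mb{X}_1$ to within $1/\Delta$, so $I(\mb{X}_1;\mb{Y}^{(1)}|W,B)\le cn$. By Fano's inequality,
$$
nR_1-o(n)\le I(\mb{X}_1;\mb{Y}^{(1)}|m_2)\le H(B|W)+cn.
$$
Inequality \eqref{eq-hV} holds unchanged for the second receiver. Hence, for every $j$,
$$
nR_2-o(n)\le h(\mb{Y}^{(2)}_{\vartheta_j})-h(\mb{Y}^{(2)}_{\vartheta_j}|W)\le\tfrac n2\log P-H(V_j|W)+cn.
$$
Add the two bounds, choose $j$ to maximize $H(V_j|W)$, and apply Theorem \ref{theo-ineq}.
\end{IEEEproof}

\section{Summary and Discussion}
We have determined, within an absolute constant, the capacity of the Gaussian dirty-paper channel whose interference gain is fixed but only known to lie in an interval. At the level of degrees of freedom, nothing improves on treating the residual interference as noise, however long the gain stays constant. Beyond that level there is a doubly logarithmic gain. It is attained by Gel'fand--Pinsker binning with a nonlinear input mapping, and Theorem \ref{theo-ineq} shows that it cannot be exceeded.

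We have not tried to optimize the additive constant. Our results concern real scalar gains and intervals, or grids that are fine relative to the noise level. They do not determine the capacity for an arbitrary fixed finite set of gains, nor for complex or matrix-valued gains.

\end{document}
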